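\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Int}{int}

\title{Middle-dimensional handlebodies and the minimal volume
of simply connected $5$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every closed simply connected $5$-manifold has a polarized
$T$-structure, and so has zero minimal volume. This settles the case left open
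by Paternain and Petean. It follows from a general theorem: for odd $n\ge 5$,
the boundary of any compact $(n+1)$-manifold with handles of index at most
$\frac{n+1}{2}$ has a polarized $T$-structure. No condition on the fundamental
group is needed. The proof rests on a local model for surgery along spheres
whose images in an orbit space cross each other. Further examples are all Stein
fillable manifolds of dimension at least $5$ and all simply connected
$7$-manifolds with torsion-free $\pi_2$.

\noindent
MSC: 53C23, 57R65, 57S15
\end{abstract}

\section{Introduction}

In \cite{Gr82} M.~Gromov defined the minimal volume $\MinVol(M)$ of a closed
manifold $M$ as the infimum of the volumes of metrics with sectional curvature
between $-1$ and $1$. By his work and that of J.~Cheeger and Gromov
\cite{CG86}, it vanishes whenever $M$ carries a suitable system of local torus
actions, called a polarized $T$-structure. G.~Paternain and J.~Petean
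\cite{PP03} constructed $T$-structures on all closed simply connected
$5$-manifolds. They obtained polarized ones on all spin manifolds and on some of
the others, and left the general non-spin case open.

Here we settle this case. Instead of treating the missing manifolds one by one,
we construct a polarized $T$-structure from a null-cobordism with handles up to
the middle dimension. The construction works in every odd dimension $n\ge5$ and
for every fundamental group.

All manifolds and actions are smooth, and corners are rounded when necessary.
Manifolds need not be connected or orientable. By a \emph{$j$-handlebody} we
mean a compact manifold built from the empty set by attaching handles of index at
most $j$. We write $D^m$ for the closed $m$-disc. We only need $T$-structures
whose tori are circles, so we use the following special case of the definition
in \cite{Gr82,PP03}.

\begin{dfn}\label{pol}
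A \emph{polarized $T$-structure} on a manifold $M$ is a finite cover by open
sets $U_i$, called \emph{charts}, with a circle action on each $U_i$, such that
for every non-empty intersection $U_I=\bigcap_{i\in I}U_i$
\begin{enumerate}
\item[(i)] $U_I$ is invariant under the circles indexed by $I$, and their actions
on $U_I$ commute;
\item[(ii)] all orbits of the torus $(S^1)^I$ on $U_I$ have the same positive
dimension.
\end{enumerate}
\end{dfn}

A closed manifold with such a structure has $\MinVol(M)=0$
(see \cite[Appendix~2]{Gr82} and \cite[\S3]{CG86}).

\begin{ex}\label{known}
By D.~Barden \cite{Ba65}, a closed simply connected $5$-manifold is the connected
sum of a spin manifold and one of the manifolds $X_j$, $-1\le j\le\infty$. It is
an oriented boundary if and only if $j\ne-1$.
\begin{enumerate}
\item[(a)] The manifolds $X_{-1}=SU(3)/SO(3)$, $X_0=S^5$ and the non-trivial
$S^3$-bundle $X_\infty$ over $S^2$ have circle actions without fixed points, and
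$X_1=X_{-1}\#X_{-1}$. So these values of $j$ reduce to the spin case by taking
connected sums.
\item[(b)] For $1<j<\infty$ the manifold $X_j$ is not spin and
$H_2(X_j)=(\Z/2^j)^2$. By J.~Koll\'ar \cite{Ko06}, no manifold with such a value
of $j$ has a circle action without fixed points.
\end{enumerate}
\end{ex}

The manifolds in \ref{known}.(b) are covered by our main result.

\begin{thm}\label{mthm}
Let $k\ge2$ and let $W$ be a $(k+1)$-handlebody of dimension $2k+2$. Then
$\partial W$ has a polarized $T$-structure. In particular,
$\MinVol(\partial W)=0$.
\end{thm}

\begin{cor}\label{mcor}
Each of the following closed manifolds has a polarized $T$-structure and zero
minimal volume:
\begin{enumerate}
\item[(a)] every simply connected $5$-manifold;
\item[(b)] every connected oriented $5$-manifold with fundamental group $\pi$
which either is spin and represents zero in $\Omega_5^{Spin}(B\pi)$, or has
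non-spin universal cover and represents zero in $\Omega_5^{SO}(B\pi)$;
\item[(c)] every Stein fillable manifold of dimension at least $5$;
\item[(d)] every simply connected $7$-manifold with torsion-free $\pi_2$.
\end{enumerate}
\end{cor}

\begin{ex}
The theorem applies to the unit tangent bundle of any closed manifold of
dimension at least $3$. It is false for $k=1$: every closed orientable
$3$-manifold bounds a $2$-handlebody, while hyperbolic manifolds have positive
simplicial volume and hence positive minimal volume \cite{Gr82}. For $k=2$ the
bound on the index is optimal. Indeed, the product of a closed orientable
hyperbolic surface and a closed hyperbolic $3$-manifold bounds a $4$-handlebody
and has positive simplicial volume.
\end{ex}

The closest earlier constructions are Gromov's connected sum
\cite[Appendix~2]{Gr82} and its extension in \cite{PP03} to surgery on spheres
which embed in the orbit space. Spheres of the middle dimension only immerse in
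the orbit space. The new ingredient is the treatment of their double points.

\section{Local models}

This section collects the pieces used in the construction. Given a polarized
$T$-structure, we call an open set \emph{plain} if it lies in one chart, meets no
other chart, and is a union of free orbits.

\begin{ntt}\label{ball}
Let $a\in\{0,1\}$ and let $b\ge2$ be even. We denote by $h$ the circle action on
$\R^b=\C^{b/2}$ by scalar multiplication. It is free outside the origin. Let
$D(r)\subset\R^b$ be the open ball of radius $r$, and put
$$
Q(r)=(-r,r)^a\times D(r).
$$
A bar denotes the closure. We write $(v,y)$ for the coordinates in
$\R^a\times\R^b$, and $t$ for the coordinate in $S^1=\R/10\Z$.

Fix a smooth convex function $\beta\colon[0,\infty)\to[0,\infty)$ which vanishes
on $[0,\frac12]$ and has $\beta(1)>\frac14$. Then
$$
B=\{(v,y,t):\ |v|^2+t^2+\beta(|y|)\le\tfrac14\}\subset Q(1)\times[-\tfrac12,\tfrac12]
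$$
is a smooth $h$-invariant ball of dimension $a+b+1$. Over $|y|<\frac12$ it is the
product $B_0\times D(\frac12)$, where $B_0$ is the round ball of radius $\frac12$
in the coordinates $(v,t)$. Put
$$
F=(Q(2)\times S^1)\setminus\Int B .
$$
All gluings along $\partial B$ use the collar given by the gradient of the
function defining $B$. This collar is $h$-invariant, and it is a product with
$D(\frac12)$ over $|y|<\frac12$.
\end{ntt}

The first lemma is Gromov's. We prove it because we need to know where the
structure changes.

\begin{lem}[cf.~{\cite[Appendix~2]{Gr82}}]\label{sum}
Let $N_1$, $N_2$ be manifolds of the same odd dimension $d\ge3$ with polarized
$T$-structures, and let $z_i\in N_i$ lie in plain sets. Then their connected sum
at $z_1$, $z_2$, with either choice of local orientations, has a polarized
$T$-structure. It agrees with the given ones outside arbitrarily small
neighbourhoods of the orbits of $z_1$ and $z_2$.
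\end{lem}

\begin{proof}
Use \ref{ball} with $a=0$ and $b=d-1$. Choose invariant neighbourhoods
$\bar D(2)\times S^1$ of the two orbits inside the plain sets. The connected sum
replaces their interiors by $Z=F\cup_{\partial B}F$, where the gluing map is the
identity or $t\mapsto-t$. The action $h$ and the function $y$ are defined on $Z$,
and $Z\cap\{|y|<\frac12\}$ is the product of a circle and $D(\frac12)$.

Remove both copies of $\bar D(1)\times S^1$ from the old charts. Add the chart
$Z\cap\{|y|>\frac14\}$ with the action $h$, and the chart $Z\cap\{|y|<\frac12\}$
with the rotation of the circle factor. There are no new triple intersections.
On each new double intersection the two actions define a free action of the
$2$-torus.
\end{proof}

\begin{lem}\label{binding}
Let $Y$ be a compact manifold whose boundary has a polarized $T$-structure. Then
$$
\partial(Y\times D^2)=(Y\times S^1)\cup(\partial Y\times D^2)
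$$
has a polarized $T$-structure for which $\Int Y\times S^1$ is plain, the action on
it being the rotation of $S^1$.
\end{lem}

\begin{proof}
One chart is the complement of $\partial Y\times\frac12D^2$, with the action
induced by the rotation of $D^2$. The others are the sets $O\times\Int D^2$, where
$O$ is a chart of $\partial Y$, with the action on the first factor.
\end{proof}

The next lemma is a standard fact about handlebodies. Its symplectic analogue is
due to K.~Cieliebak \cite{Ci02}.

\begin{lem}\label{split}
Let $k\ge1$. A $k$-handlebody of dimension $2k+2$ is diffeomorphic to
$P\times D^2$ for some $k$-handlebody $P$ of dimension $2k$.
\end{lem}

\begin{proof}
Let $1\le i\le k$ and suppose that the union of the handles of index less than
$i$ is $P\times D^2$, where $P$ is an $(i-1)$-handlebody. The attaching spheres of
the $i$-handles have dimension $i-1$, and $P\times S^1$ has a spine of dimension at
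most $i$. By general position in $\partial(P\times D^2)$ the spheres miss this
spine, so they can be homotoped into $\partial P\times\{0\}$. Since
$2(i-1)<2k-1$, we can make them embedded and disjoint there. Since $2i\le 2k+1$,
the homotopy can be replaced by an isotopy in $\partial(P\times D^2)$.

The normal bundle of each sphere is now $\nu\oplus\R^2$, where $\nu$ has rank
$2k-i$. Read in the framing of the handle, the summand $\R^2$ defines a map from
$S^{i-1}$ to the Stiefel manifold of $2$-frames in $\R^{2k-i+2}$. This manifold is
$(2k-i-1)$-connected, and $i-1\le 2k-i-1$. So the framing is homotopic to the sum
of a framing of $\nu$ and the standard framing of $\R^2$. Thus the $i$-handles are
products of $D^2$ with handles attached to $P$.
\end{proof}

From now on $k\ge2$, and we write
$$
k=a+b,\qquad a\in\{0,1\},\quad b\ge2\text{ even}.
$$
We fix an embedding $[-5,5]^a\subset S^a=\partial D^{a+1}$. Its image is a point
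if $a=0$ and an arc if $a=1$. It gives an inclusion
$\bar Q(5)\subset S^a\times\bar D(5)$.

\begin{lem}\label{tubes}
Let $\bD$ be a finite disjoint union of $(k+1)$-discs and let $\bS=\partial\bD$.
Let $e_p\colon\bar Q(5)\to\bS$ be finitely many embeddings with disjoint images.
Then they extend to embeddings with disjoint images
$$
\tau_p\colon D^{a+1}\times\bar D(5)\to\bD,
$$
meeting $\bS$ transversally in $S^a\times\bar D(5)$, with the following property.
Put
$$
T_p(r)=\tau_p(D^{a+1}\times D(r)),\qquad
\bD_0=\bD\setminus\bigcup\nolimits_p\bar T_p(4),\qquad \bS_0=\bS\cap\bD_0.
$$
Let $J$ be a closed interval, and let
$$
A=\begin{cases}(\bS_0\times J)\cup(\bD_0\times\partial J)&\text{if }a=0,\\
\bS_0&\text{if }a=1.\end{cases}
$$
Then $A$ has a polarized $T$-structure for which the part of $A$ lying over each
$T_p(5)\setminus\bar T_p(4)$ is plain, with the action $h$ on the second coordinate
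of $\tau_p$.
\end{lem}

\begin{proof}
For each $p$ take a smooth convex $h$-invariant ball
$\Delta_p\subset\R^{a+1}\times\R^b$ which coincides with $D^{a+1}\times D(6)$ over
$D(6)$. Form its boundary connected sum with the component of $\bD$ containing the
image of $e_p$, using a small disc of $\partial\Delta_p$ lying over the complement of
$\bar D(6)$. The result is diffeomorphic to $\bD$. We choose the orientation of each
sum so that $e_p$ and the inclusion $\bar Q(5)\subset\partial\Delta_p$ induce the
same orientation. By the disc theorem, and since $k\ge2$, the diffeomorphism can
then be chosen to identify these two embeddings for all $p$. Let $\tau_p$ be the
inclusion of $D^{a+1}\times\bar D(5)$ in $\Delta_p$.

The manifold $A$ is the double of $\bD_0$ if $a=0$, and its boundary if $a=1$. In
both cases it has odd dimension $b+1\ge3$. Let $A_p$ be the double, respectively
the boundary, of the part of $\Delta_p$ over $\R^b\setminus\bar D(4)$. Then $A$ is
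obtained from a disjoint union of spheres $S^{b+1}$ by connected sums with the
manifolds $A_p$. The spheres carry the free Hopf action, and $h$ acts freely on
$A_p$. The orbits at which the sums are taken lie over the complement of
$\bar D(6)$. Repeated use of Lemma~\ref{sum} gives the required structure.
\end{proof}

\begin{ntt}\label{plumb}
Let $\Pi$ be the plumbing of two copies of $S^a\times(-5,5)^a$. That is, we identify
their subsets $(-5,5)^a\times(-5,5)^a$ by interchanging the factors. For $r\le5$ let
$\Pi(r)\subset\Pi$ be the union of the two copies of $S^a\times(-r,r)^a$. Thus
$\Pi(r)$ consists of three points if $a=0$, and is a punctured torus if $a=1$.

In $\Pi(3)\times S^1$ place the first core sphere $S^a$ at the level $t=0$ and the
second at the level $t=5$. Each has a tubular neighbourhood $S^a\times B_0$.
Replace both neighbourhoods by $D^{a+1}\times\partial B_0$, and call the resulting
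manifold $\Phi$.
\end{ntt}

\begin{lem}\label{phi}
The manifold $\Phi$ has a free circle action $\varphi$ which coincides with the
rotation of $S^1$ on $(\Pi(3)\setminus\bar\Pi(1))\times S^1$.
\end{lem}

\begin{proof}
If $a=0$, then $\Phi$ is a connected sum of three circles, hence a circle, and
$\Pi(3)\setminus\bar\Pi(1)$ is empty.

Let $a=1$. Put $\Sigma=\bar\Pi(\frac34)$, and let $\Phi_1\subset\Phi$ be the result
of the two surgeries on $\Sigma\times S^1$. In $\Phi_1$ each of the surfaces
$\Sigma\times\{0\}$ and $\Sigma\times\{5\}$ is cut along a core curve and capped off
with two discs, so it becomes a disc. These two discs cut $\Phi_1$ into two pieces.
Each piece is $\Sigma\times[0,5]$ with a $2$-handle attached along one core curve at
the bottom and a $2$-handle attached along the other core curve at the top. Read
from the bottom, it is a disc times an interval with a $1$-handle and a $2$-handle
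attached. These cancel, because the core curves meet exactly once.

Hence $\Phi_1$ is a solid torus with meridian $\partial\Sigma\times\{0\}$. The orbits
of the rotation on $\partial\Sigma\times S^1$ meet this meridian once. So the rotation
extends from a collar of the boundary to a free action on $\Phi_1$.
\end{proof}

\section{Construction of a polarized $T$-structure}

We prove Theorem~\ref{mthm} by induction on $k$. First we present $M=\partial W$ as
the result of surgery on a link of $k$-spheres lying in a plain set $\Int Y\times S^1$.
Next we arrange that the link projects to a framed immersion in $Y$. Near each double
point we find an action of the $2$-torus whose fixed set is the manifold $\Phi$ of
\ref{plumb}. Finally, we cover the remaining parts of the handles using
Lemma~\ref{tubes} and check the conditions of Definition~\ref{pol}.

\paragraph{I.}
We claim that $W$ is obtained by attaching $(k+1)$-handles to $Y\times D^2$, where $Y$
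is a $k$-handlebody of dimension $2k$ and $\partial Y$ has a polarized $T$-structure.

By Lemma~\ref{split}, the union of the handles of $W$ of index at most $k$ is
$P\times D^2$. If $k\ge3$, we take $Y=P$ and apply the induction hypothesis to $P$.

Let $k=2$, and let $P_1\subset P$ be the union of the handles of index at most $1$.
Form $Y$ from $P$ by attaching a new $2$-handle along the belt circle of each
$2$-handle of $P$, with the product framing. On the boundary this reverses the
surgeries, so $\partial Y\cong\partial P_1$. By Lemma~\ref{split}, $P_1$ is the product
of $D^2$ and a compact surface, whose boundary is a union of circles. So $\partial Y$
has a polarized $T$-structure by Lemma~\ref{binding}.

In $\partial(P\times D^2)$ the belt circles bound disjoint discs, namely the cocores in
$P\times\{pt\}$, and their framings extend over these discs. Thus $Y\times D^2$ is
$P\times D^2$ with trivial $2$-handles attached. These can be cancelled by $3$-handles,
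which proves the claim.

\smallskip
Give $M_0=\partial(Y\times D^2)$ the structure of Lemma~\ref{binding}. Let $U$ be the
chart containing $\Int Y\times S^1$, and denote its action by $f$. Handles of the same
index can be attached simultaneously, so $M$ is obtained from $M_0$ by surgery on a
framed link $\bS$ of $k$-spheres. Write $\bS=\partial\bD$, where $\bD$ is a disjoint union
of discs.

Let $I\subset S^1$ be the arc $(-2,7)$. The complement of $\Int Y\times I$ in $M_0$ is
diffeomorphic to $Y\times[0,1]$, so it has a spine of dimension at most $k$. Since
$\dim M_0=2k+1$, the link can be isotoped off this spine, and then into $\Int Y\times I$.

\paragraph{II.}
We use the compression theorem of Rourke and Sanderson \cite{RS01}: if a closed
submanifold of $N\times\R$ has dimension less than $\dim N$ and carries a nowhere zero
normal vector field, then an isotopy makes this field parallel to $\R$. Apply it to one
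vector of the framing of $\bS$. The projection $\bS\to\Int Y$ becomes an immersion, framed
by the other $k$ vectors. After a small perturbation its only multiple points are
transversal double points.

Let $p$ run over the preimages of the double points, and let $\bar p$ be the other point
with the same image as $p$. Near each double point choose coordinates in which the two
sheets are complementary coordinate planes. We may assume that near this point the
framing of each sheet is given by the coordinate vectors of the other plane. A thin
tubular neighbourhood then gives an immersion
$$
g\colon\bS\times\bar Q(5)\to\Int Y
$$
inducing the framing, and embeddings $e_p\colon\bar Q(5)\to\bS$ with disjoint images and
$e_p(0)=p$, such that the only identifications made by $g$ are
\begin{equation}\label{ident}
g(e_p(z),w)=g(e_{\bar p}(w),z),\qquad z,w\in\bar Q(5).
\end{equation}

Extend the $e_p$ to embeddings $\tau_p$ as in Lemma~\ref{tubes}, and keep the notation of
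that lemma. Fix a collar $\bS\times[0,1)\subset\bD$ which in the coordinates of each
$\tau_p$ is the radial collar of $D^{a+1}$ times the identity.

Let $\theta\colon\bS\to I$ be the height function of the link. Any other function giving the
same order to each pair $\theta(p)$, $\theta(\bar p)$ defines an isotopic framed link, by
linear interpolation. So we may assume that $\theta$ takes values in $[0,5]$, is constant
on each $\bS\cap T_p(5)$, and satisfies $\{\theta(p),\theta(\bar p)\}=\{0,5\}$. Define
$$
G\colon\bS\times\bar Q(5)\times S^1\to\Int Y\times S^1,\qquad
G(s,w,t)=(g(s,w),\,t+\theta(s)).
$$
It is an embedding on $\bS\times B$, and
\begin{equation}\label{surg}
M=\big(M_0\setminus G(\bS\times\Int B)\big)\cup(\bD\times\partial B).
\end{equation}

We keep all charts of $M_0$ other than $U$, and replace $U$ by the $f$-invariant open set
$$
U'=U\setminus G(\bS\times\bar Q(1)\times S^1).
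$$
The new charts constructed below meet none of these charts except $U'$. To describe them,
for a subset $Z\subset\bD$ and $1<r\le5$ we put
$$
Z[r]=\Big(G\big((Z\cap\bS)\times Q(r)\times S^1\big)\setminus G(\bS\times\Int B)\Big)
\cup(Z\times\partial B)\subset M .
$$

\paragraph{III.}
Fix a double point, with preimages $p$ and $\bar p$. For $r=3,5$ consider the open set
$$
X(r)=T_p(r)[r]\cup T_{\bar p}(r)[r]\subset M .
$$
The sets $X(5)$ belonging to different double points are disjoint. By \eqref{ident}, the
image under $g$ of $\big(\bS\cap(T_p(r)\cup T_{\bar p}(r))\big)\times Q(r)$ is
$$
\Pi(r)\times D(r)\times D(r).
$$
Call the last two coordinates $x$ and $y$. On the sheet through $p$, the coordinate $x$ is
the $\R^b$-coordinate of $\tau_p$ and $y$ is the normal $\R^b$-coordinate. On the sheet
through $\bar p$ their roles are interchanged.

Thus $X(r)$ is obtained from $\Pi(r)\times D(r)\times D(r)\times S^1$ by removing two tubes,
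at the levels $0$ and $5$, and gluing in $T_p(r)\times\partial B$ and
$T_{\bar p}(r)\times\partial B$. The functions $x$ and $y$ extend continuously to $X(5)$. On
$T_p(5)\times\partial B$ we read $x$ from the first factor and $y$ from the second, and on
$T_{\bar p}(5)\times\partial B$ we do the opposite.

Applying $h$ to $x$ or to $y$ preserves both tubes and is compatible with the gluing maps
and collars. This gives two commuting circle actions $h_x$ and $h_y$ on $X(5)$, which
preserve $X(3)$.

Since $B$ is a product near the origin of $\R^b$, we have
$$
X(3)\cap\{|x|<\tfrac12,\ |y|<\tfrac12\}=\Phi\times D(\tfrac12)\times D(\tfrac12).
$$
We cover $X(3)$ by three charts:
\begin{equation}\label{xcharts}
\begin{array}{ll}
X(3)\cap\{|x|>\frac14\}&\text{with the action }h_x,\\[2pt]
X(3)\cap\{|y|>\frac14\}&\text{with the action }h_y,\\[2pt]
\Gamma=\Phi\times D(\frac12)\times D(\frac12)&\text{with the action }\varphi
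\text{ of Lemma~\ref{phi}}.
\end{array}
\end{equation}
We add two more charts, both contained in $X(5)$:
\begin{equation}\label{ccharts}
\begin{array}{ll}
C_p=(T_p(5)\setminus\bar T_p(2))[2]&\text{with the action }h_x,\\[2pt]
C_{\bar p}=(T_{\bar p}(5)\setminus\bar T_{\bar p}(2))[2]&\text{with the action }h_y.
\end{array}
\end{equation}
On $C_p$ we have $|x|>2>|y|$, and on $C_{\bar p}$ we have $|y|>2>|x|$. So $C_p$,
$C_{\bar p}$ and $\Gamma$ are pairwise disjoint.

\begin{lem}\label{checkx}
Every non-empty intersection of charts taken from $U'$, \eqref{xcharts} and
\eqref{ccharts} satisfies conditions (i) and (ii) of Definition~\ref{pol}.
\end{lem}

\begin{proof}
The trace of each of these charts on $X(5)$ is invariant under $h_x$ and $h_y$. Its trace on
$U'$ is defined by conditions on the projection to $Y$, so it is invariant under $f$. Next,
$$
\Gamma\cap U'=(\Pi(3)\setminus\bar\Pi(1))\times S^1\times D(\tfrac12)\times D(\tfrac12),
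$$
and on this set $\varphi=f$ by Lemma~\ref{phi}. The other non-empty traces on $\Gamma$ are
given by $|x|>\frac14$ or $|y|>\frac14$. So all traces on $\Gamma$ are invariant under
$\varphi$. Both $f$ and $\varphi$ commute with $h_x$ and $h_y$. This proves (i).

On a given intersection the actions which occur form a subset of
$\{h_x,\,h_y,\,f\text{ or }\varphi\}$. The action $h_x$ occurs only where $x\ne0$, and $h_y$
only where $y\ne0$. The actions $f$ and $\varphi$ are free and preserve $x$ and $y$. Hence the
torus formed by the distinct actions which occur acts freely. This proves (ii).
\end{proof}

\paragraph{IV.}
It remains to cover the open set $R=\bD_0[2]$. By \eqref{ident}, two sheets of
$g(\bS\times Q(2))$ overlap only over the sets $T_p(2)$. Hence $G$ identifies $R$ with
$$
(\bS_0\times F)\cup(\bD_0\times\partial B),
$$
and $R\cap U'=\bS_0\times(Q(2)\setminus\bar Q(1))\times S^1$, where $f$ rotates the last factor.

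A point of $R\cap X(5)$ has $|x|>4$ or $|y|>4$, so $R$ is disjoint from every $X(3)$. The set
$R\cap C_p$ is the part of $R$ over $T_p(5)\setminus\bar T_p(4)$. Since $\theta$ is constant on
$\bS\cap T_p(5)$, the circle of $C_p$ acts on this part by $h$ on the second coordinate of
$\tau_p$, and trivially on $F$ and $\partial B$.

Below $O$ runs over the charts of the manifold $A$ of Lemma~\ref{tubes}. There are two cases.

\subparagraph{$k$ even:}
Here $a=0$. Put $J=S^1\setminus(-\frac12,\frac12)$, and let $y$ be the $\R^b$-coordinate on
$F\supset\partial B$. Then
$$
R\cap\{|y|<\tfrac12\}=\big((\bS_0\times J)\cup(\bD_0\times\partial J)\big)\times D(\tfrac12)
=A\times D(\tfrac12).
$$
We cover $R$ by the charts $\tilde O=O\times D(\frac12)$, with the action of $O$, and by the
chart $H=R\cap\{|y|>\frac14\}$, with the action $h$ on $F$ and $\partial B$. The charts
$\tilde O$ do not meet $U'$.

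\subparagraph{$k$ odd:}
Here $a=1$ and $A=\bS_0$. We cover $R$ by the charts
$$
\tilde O=(O\times F)\cup(O\times[0,1)\times\partial B),
$$
with the action of $O$, and by the chart $H=(\bD_0\setminus\bS_0)\times\partial B$, with a free
circle action on the odd-dimensional sphere $\partial B$. The chart $H$ does not meet $U'$.

\begin{lem}\label{checkr}
Every non-empty intersection of charts which involves $H$ or some $\tilde O$ satisfies
conditions (i) and (ii) of Definition~\ref{pol}.
\end{lem}

\begin{proof}
Such an intersection lies in $R$. So it involves only charts among $U'$, $H$, the $\tilde O$,
and at most one $C_p$.

Suppose first that no $C_p$ is involved. In the product descriptions above, the circles of the
charts $\tilde O$ act on the factor $A$. The circle of $H$ acts on the coordinate $y\neq 0$ if $k$
is even, and on the factor $\partial B$ if $k$ is odd. The circle of $U'$ acts on the coordinate
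$t$. The conditions defining the intersection are preserved by each circle involved, and these
circles commute. The orbit dimension is the orbit dimension on the corresponding intersection of
charts of $A$ (zero if there are none), plus one for each of $H$ and $U'$ that is involved. So it
is constant and positive.

Now suppose that $C_p$ is involved. By Lemma~\ref{tubes}, exactly one chart $\tilde O$ meets $C_p$.
Their intersection is invariant, and their actions coincide on it. The circle of $C_p$ acts freely
on $T_p(5)\setminus\bar T_p(4)$, while the circles of $H$ and $U'$ act only on the factors $F$ and
$\partial B$. So (i) holds, and the orbit dimension is one, plus one for each of $H$ and $U'$ that
is involved.
\end{proof}

The sets $T_p(3)$, $T_p(5)\setminus\bar T_p(2)$ and $\bD_0$ cover $\bD$. By \eqref{surg}, the sets
$X(3)$, $C_p$ and $R$ therefore cover the part of $M$ not covered by $U'$ and the unchanged charts
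of $M_0$. Intersections involving no new chart satisfy Definition~\ref{pol} because they did so in
$M_0$. All other intersections are dealt with by Lemmas~\ref{checkx} and~\ref{checkr}. This
completes the proof of Theorem~\ref{mthm}.

Note that the resulting structure has the non-empty plain set
$\big(\Int Y\setminus g(\bS\times\bar Q(5))\big)\times S^1$.

\section{$5$-manifolds and Stein boundaries}

We now deduce Corollary~\ref{mcor}.

\paragraph{I.}
Let $M$ be as in \ref{mcor}.(b). Choose a connected null-cobordism $W$ over $B\pi$, spin in the
first case and oriented in the second. The map $\pi_1(W)\to\pi$ is onto, and its kernel is normally
generated by finitely many elements. After surgery on circles in the interior of $W$, compatible
with the spin structure in the first case, the map $\pi_1(M)\to\pi_1(W)$ is an isomorphism.

Now $\pi_2(W,M)$ is the cokernel of $\pi_2(M)\to\pi_2(W)$. It is finitely generated over $\Z[\pi]$,
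being the first possibly non-zero homotopy group of a finite pair. Represent generators by disjoint
embedded $2$-spheres in $\Int W$. In the spin case their normal bundles are trivial. In the other
case $w_2$ is non-zero on $\pi_2(M)$, so we can make the normal bundles trivial by adding classes
from $\pi_2(M)$. Surgery on these spheres makes the pair $(W,M)$ $2$-connected.

By a theorem of C.~T.~C.~Wall \cite{Wa71}, if a cobordism $W$ on $M$ is $r$-connected relative to
$M$ and $r\le\dim W-4$, then it is built on $M$ from handles of index greater than $r$. Here $r=2$
and $\dim W=6$. The dual decomposition presents $W$ as a $3$-handlebody, and Theorem~\ref{mthm}
gives (b).

\paragraph{II.}
Let $M$ be a closed simply connected $5$-manifold. If $M$ is spin, then (b) applies, since
$\Omega_5^{Spin}=0$. If $M$ is not spin and is an oriented boundary, then (b) applies again. This
includes all manifolds in \ref{known}.(b).

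Otherwise $M\cong X_{-1}\#M'$ with $M'$ spin, by Barden's classification. The circle
$\{\mathrm{diag}(z,z,z^{-2})\}\subset SU(3)$ is not conjugate to a subgroup of $SO(3)$, because its
general element does not have the eigenvalue $1$. So it acts on $X_{-1}=SU(3)/SO(3)$ without fixed
points. Made effective, this action is a polarized $T$-structure with one chart, whose principal
orbits form a plain set. The structure on $M'$ has a non-empty plain set as well, so
Lemma~\ref{sum} gives (a).

\paragraph{III.}
A Stein domain of complex dimension $k+1$ is a $(k+1)$-handlebody, since the critical points of a
strictly plurisubharmonic Morse function have index at most $k+1$. This gives (c). By J.~Bowden,
D.~Crowley and A.~Stipsicz \cite{BCS14}, every closed simply connected $7$-manifold with
torsion-free $\pi_2$ is the boundary of a Stein domain. This gives (d).

\begin{rem}
By \cite{PP03}, a closed manifold with a $T$-structure has zero minimal entropy: it has metrics of
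unit volume whose geodesic flows have arbitrarily small topological entropy. So this also holds for
all manifolds in Theorem~\ref{mthm} and Corollary~\ref{mcor}.

In odd dimensions $n\ge7$ not every simply connected manifold bounds an
$\frac{n+1}{2}$-handlebody, and we do not decide whether all of them have zero minimal volume.
\end{rem}

\end{document}
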